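\documentclass[10pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}
\def\ep{\varepsilon}
\def\B{\mathcal{B}}
\def\En{\mathcal{E}}
\def\F{\mathbb{F}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Prob}{\mathbb{P}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\per}{per}

\begin{document}
\title{The circular law for random signings\\ of arbitrary regular digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_n$ be obtained from the adjacency matrix of a deterministic $d$-regular digraph on $n$ vertices by putting independent random signs on the edges. We prove that the eigenvalue distribution of $d^{-1/2}X_n$ converges to the circular law whenever $d\ge\exp((\log\log n)^3)$. No connectivity, expansion or symmetry of the digraph is assumed. For signs on regular digraphs this answers a question of Tikhomirov. The answer was known to be positive for entries with a sufficiently continuous law, and negative for a law with an atom at zero. The proof rests on a rank inequality that holds simultaneously for exponentially many submatrices.
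\end{abstract}

\section{Introduction}

\subsection{General information}

Let $\Gamma_n=([n],E)$ be a digraph without loops or multiple edges in which all in-degrees and out-degrees equal $d=d(n)$. Pairs of opposite edges are allowed. We study the matrix
\begin{equation}\label{X}
X_n=\bigl(\xi_{ij}\mathbf 1_{(i,j)\in E}\bigr)_{i,j=1}^n,
\end{equation}
where the $\xi_{ij}$ are independent uniform signs. The variances of the entries of $d^{-1/2}X_n$ form a doubly stochastic matrix, so one expects its eigenvalues to fill the unit disk uniformly.

For i.i.d.\ entries this statement, the \textit{circular law}, goes back to Girko \cite{Gir} and Bai \cite{Bai}, and its final form is due to Tao and Vu \cite{TV}. It has been extended to matrices with a random support, for instance in \cite{Cook,RT}, and to dense variance profiles in \cite{CHNR,AEK}. A sparse deterministic support is harder, because it may have narrow bottlenecks and good bounds on the least singular value are not available. Tikhomirov \cite[Problem 9]{Tik} asked whether the circular law holds for every doubly stochastic profile with polynomially small entries.

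The closest earlier work is that of Han and Song \cite{HS}. They prove the circular law for every doubly stochastic profile whose largest entry tends to zero, provided that the concentration function of the entries satisfies a Dini condition. This condition excludes atoms. They also give a counterexample: for entries equal to $0,\pm\sqrt2$ and every $a<1/3$ there are profiles bounded by $n^{-a}$ for which the eigenvalue distribution tends to the point mass at the origin. Random signs fall under neither result. For signs, the results on sparse deterministic supports that we know of use a band structure, see \cite{JJLO,Han}. Here we treat signs on an arbitrary regular digraph.

Several ingredients come from earlier work. The comparison of a sum of signs with a lazy sum is due to Hal\'asz \cite{Hal} and to Kahn, Koml\'os and Szemer\'edi \cite{KKS}. Bounding a permanent or a determinant through diagonal scalings is the idea behind Gurvits' capacity \cite{Gur}. We control small singular values by integrality, as in L\"uck's approximation theorem \cite{Lu}. The comparison of a log-determinant with the logarithm of its second moment is central in \cite{HS}. Other sources are named where they are used.

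\subsection{Basic notations and main results}

Denote by $\mu_n$ the normalized counting measure of the eigenvalues of $d^{-1/2}X_n$.

\begin{thm}\label{th:main}
Let $\Gamma_n$ be any sequence of $d$-regular digraphs with
\begin{equation}\label{deg}
d\ge \exp\bigl((\log\log n)^3\bigr).
\end{equation}
Then $\mu_n$ converges weakly in probability to the uniform distribution on the unit disk.
\end{thm}

\begin{rema}
Condition \eqref{deg} holds if $d\ge n^c$ for a fixed $c>0$, which is the range of Tikhomirov's question. We do not claim that \eqref{deg} is optimal. Profiles whose nonzero variances are unequal are not covered, since the proof uses that the entries are integers.
\end{rema}

We write $X=X_n$ and $\ell=\log n$, and ``w.h.p.'' means with probability $1-o(1)$. Positive constants $C,c$ may depend on the point $z$ fixed in Section 2, and $a\lesssim b$ means $a\le\ell^Cb$. By \eqref{deg}, every positive power of $d$ exceeds every power of $\ell$. We put
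\[
L=50\ell,\quad \gamma=d^{-1/3},\quad \kappa=d^{-0.7},\quad \alpha=d^{-0.1},\quad \eta=d^{-0.18},\quad \delta=d^{-1/2000}.
\]
The number of edges from $I$ to $J$ is $e(I,J)$, and $\partial S=e(S,S^c)=e(S^c,S)$. For a nonnegative matrix $p$ we write $p(I,J)=\sum_{i\in I,j\in J}p_{ij}$.

A \textit{block} $(I,J)$ of a matrix is its submatrix with rows $I$ and columns $J$, and a \textit{line} is a row or a column. A set of rows (or of columns) of a block is \textit{removable} if deleting it does not lower the rank. A line is \textit{essential} if deleting it lowers the rank. Thus a block has no essential row exactly when its left kernel contains a vector without zero coordinates.

Section 2 reduces the theorem to a lower bound for one determinant and describes the method. That bound is proved in Sections 3--7.

\section{Strategy for the proof of the circular law}

Let $P$ be the adjacency matrix of $\Gamma_n$ divided by $d$. We use the following fact from \cite[Sections 1.2 and 2]{HS}, valid whenever $d\to\infty$: for fixed $|z|\le1$,
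\begin{equation}\label{per}
\E|\det(d^{-1/2}X-z)|^2=\per(P+|z|^2I)=\exp\{n(|z|^2-1+o(1))\}.
\end{equation}
The permanent increases with $|z|$, so \eqref{per} also holds along sequences $z_n\to z$ with $|z|<1$.

Fix $z$ with $0<|z|<1$. Choose $\zeta=(a+bi)/3$ with $a,b\in\mathbb Z$, $3\nmid a$ and $|\zeta-z\sqrt d|\le1$. Set
\[
z_n=\zeta/\sqrt d,\qquad \theta=1-|z_n|^2 .
\]
Note that $\theta$ stays away from $0$ and $1$.

\begin{pro}\label{pr:lower}
For every $\ep>0$, w.h.p. $\log|\det(d^{-1/2}X-z_n)|^2\ge-(\theta+\ep)n$.
\end{pro}

\begin{proof}[Proof of Theorem \ref{th:main}]
The functions $u_n(z)=n^{-1}\log|\det(d^{-1/2}X-z)|^2$ are subharmonic, and $u_n\le\log(1+|z|^2)$ by Hadamard's inequality. Let $u_*(z)=|z|^2-1$. By \eqref{per} and Markov's inequality, the integral of $(u_n-u_*)_+$ over the unit disk tends to zero in probability. Every subsequence has a further subsequence along which, almost surely, this integral tends to zero and $\liminf u_n(z_n)\ge u_*(z)$ for a countable dense set of points $z$.

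Along it $(u_n)$ is precompact in $L^1_{loc}$ of the open disk. A subharmonic limit $u$ satisfies $u\le u_*$, and $u(z)\ge\limsup u_n(z_n)\ge u_*(z)$ on the dense set. Upper semicontinuity gives $u=u_*$. Hence $\mu_n=\Delta u_n/4\pi$ converges vaguely on the open disk to the measure with density $1/\pi$. This measure has mass one, so the convergence is weak.
\end{proof}

For a matrix $N$ and real vectors $t,b$ put $g_{ij}=t_j-b_i$ and consider the regularized determinant
\begin{equation}\label{Phi}
\Phi(N;t,b)=\log\det(1+\widetilde N\widetilde N^*)=\log\sum_{|I|=|J|}|\det N[I,J]|^2e^{t(J)-b(I)},
\end{equation}
where $\widetilde N_{ij}=N_{ij}e^{g_{ij}/2}$ and $t(J)=\sum_{j\in J}t_j$. It is a nonnegative convex function of $(t,b)$.

In Section 3 we replace $d^{-1/2}X-z_n$ by a matrix $N$ in which some entries, called marked, carry a tiny noise. The price is that a few lines are thinned out, so we do this only where the digraph is well connected. The noise yields a scaling $(t,b)$ in which the regularization is negligible and $g\le L$ on the marked entries. It then suffices to bound $\Phi$ from below for all such scalings. Large values of $g$ are handled by a rank inequality for blocks without marked entries (Sections 4 and 5). Moderate values are handled by concentration (Section 6). Section 7 combines the two bounds.

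\section{Comparison with a noisy matrix}

\subsection{The well connected vertices}

For $x\in\mathbb R^n$ let
\[
\En(x)=\frac1d\sum_{(i,j)\in E}(x_i-x_j)^2,\qquad \En_v(x)=\frac1d\sum_{j\sim v}(x_j-\bar x_v)^2 .
\]
Here $j\sim v$ runs over the other endpoints of the $2d$ edges at $v$, and $\bar x_v$ is the mean of these $x_j$. Clearly $\sum_v\En_v\le2\En$.

\begin{lem}\label{l:B}
There is a set $\B\subset[n]$ with the following properties. Call a vertex in-crowded (out-crowded) if it has at least $\alpha d$ in-neighbours (out-neighbours) in $\B$.
\begin{itemize}
\item[(i)] $\En_v\le\En/(\alpha d)$ for $v\in\B$.
\item[(ii)] Each $v\in\B$ has at least $d/2$ in-crowded out-neighbours and at least $d/2$ out-crowded in-neighbours.
\item[(iii)] $|S\setminus\B|\le C(\partial S+\alpha|S|)$ for every $S\subset[n]$.
\end{itemize}
\end{lem}

\begin{proof}
A union of sets satisfying (i) and (ii) satisfies them too. Let $\B$ be the largest such set. In (iii) we may assume $\partial S\le|S|$. Let $S_0$ consist of the vertices of $S$ with all neighbours in $S$, so that $|S\setminus S_0|\le2\partial S$.

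Let $\En^S\le\En$ be the part of $\En$ coming from edges inside $S$. At most $2|S|/d$ diagonal entries of its matrix are below $1$, and its off-diagonal part has squared Hilbert--Schmidt norm at most $4|S|/d$. So at most $18|S|/d$ of its eigenvalues are below $1/2$. For $v\in S_0$ put $s_v=\sum\En_v(\phi)/\En^S(\phi)$, where $\phi$ runs over orthonormal eigenvectors with eigenvalues in $(0,1/2)$. Since $\sum_{v\in S_0}\En_v\le2\En^S$, we have $\sum s_v\le36|S|/d$. Split $x|_S$ into its components with eigenvalues below and above $1/2$, and use $\En_v(y)\le2\|y\|^2/d$ for the second one. This gives $\En_v\le(2s_v+8/d)\En^S$. Hence (i) holds for all but $C\alpha|S|$ vertices of $S_0$.

Start with these vertices. Repeatedly delete a vertex if more than $d/2$ of its out-neighbours have fewer than $\alpha d$ in-neighbours in the current set, or if the same holds with directions reversed. Charge each deletion to the edges that caused it. A vertex of $S$ receives at most $\alpha d$ charged edges in each direction, so there are at most $4\alpha|S|$ deletions. The remaining set satisfies (i) and (ii), and so it lies in $\B$.
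\end{proof}

The next count is a simple case of Sapozhenko's method \cite{Sap}.

\begin{lem}\label{l:count}
For $k\ge1$, at most $\exp(Ck\ell^2)$ sets $S$ satisfy $|S|+\partial S\le dk$.
\end{lem}

\begin{proof}
Sample $S$ at rate $C\ell/d$. By Chernoff's bound there is an outcome $T$ with $|T|\le C'k\ell$ such that a fixed threshold on the number of in-neighbours in $T$ separates the vertices with at least $2d/3$ in-neighbours in $S$ from those with at most $d/3$. So $T$ determines $S$ up to $6\,\partial S/d\le6k$ vertices.
\end{proof}

\subsection{The matrices $M$ and $N$}

Declare each vertex of $\B$ \textit{lazy} with probability $\gamma$. All other vertices are \textit{ordinary}. In the matrix $X-\zeta$, for every lazy $v$, replace the diagonal entry by zero, keep each entry of row $v$ with probability $\kappa$, and then keep each entry of column $v$ with probability $\kappa$. Call the result $M$.

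Next \textit{mark} with probability $\kappa$ each nonzero off-diagonal entry of $M$ whose row is ordinary and belongs to $\B$. Multiply each marked entry by $1+n^{-8}\omega$, where $\omega$ is uniform on $\{kn^{-10}:1\le k\le n^{10}\}$, and divide the matrix by $\sqrt d$. Call the result $N$. All choices are independent. The lazy vertices, kept entries and marks form the \textit{pattern}.

An edge is \textit{ordinary} if both endpoints are ordinary, and \textit{eligible} if in addition its tail lies in $\B$. Let $\partial^\circ S$ be the number of ordinary edges entering or leaving $S$.

\begin{lem}\label{l:pattern}
W.h.p.\ the pattern has the following properties.
\begin{itemize}
\item[(P1)] Every vertex has at most $2\gamma d$ lazy in-neighbours and at most $2\gamma d$ lazy out-neighbours. In particular at most $2\gamma n$ vertices are lazy. A lazy line has at most $2\kappa d$ nonzero entries.
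\item[(P2)] Every set $S$ of ordinary vertices can be enlarged by lazy vertices to a set $S^+$ such that at most $\eta\,\partial^\circ S$ edges entering or leaving $S^+$ have a lazy endpoint.
\item[(P3)] There is a doubly stochastic matrix $p$, determined by the pattern and supported on the nonzero entries of $M$, with $p_{ij}=(\theta+O(\eta))/d$ on ordinary edges and $p_{ii}=1-\theta+O(\eta)$ for ordinary $i$. Its positive entries in a lazy row are at most $4d^{-0.3}$. They lie in ordinary in-crowded columns where no other lazy row of $M$ has a nonzero entry. The symmetric statement holds for lazy columns.
\item[(P4)] If $|S|+\partial S\le dk$, $k\ge1$, and no eligible edge inside $S$ is marked, then $S$ contains at most $Ck\ell^2/\kappa$ eligible edges. If $t_j-b_i\le L$ on all marked entries, then $t_j-b_i>L$ on at most $Cn\ell/\kappa$ eligible edges.
\end{itemize}
\end{lem}

\begin{proof}
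(P1) is Chernoff's bound. (P4) is a union bound over the sets of Lemma \ref{l:count} and over the $(2n)!$ orderings of the numbers $t_j$, $b_i+L$.

For the rest we argue as in spectral sparsification \cite{SS}. For lazy $v$ let
\[
\En'_v(x)=\En_v(x)+\frac1{\kappa d}\sum(x_j-\bar x_v)^2,
\]
where the sum is over the edges kept in the thinning of row $v$ and column $v$. Let $\En_v'=0$ for ordinary $v$. These forms are independent, each is at most $2d^{-0.2}\En$ by Lemma \ref{l:B}(i), and their sum has mean at most $4\gamma\En$. By the matrix Chernoff inequality \cite{Tr}, w.h.p.
\begin{equation}\label{dom}
\sum_v\En_v'\le C\ell d^{-0.2}\En .
\end{equation}
Choose $S^+$ to minimize $\En(x)$ for $x=\mathbf 1_{S^+}$. Then every lazy $v$ agrees with at least half of its neighbours, so $|x_j-\bar x_v|\ge1/2$ whenever $x_j\ne x_v$. Now (P2) follows from \eqref{dom}.

Call a column a leaf of the lazy row $v$ if $M$ has a nonzero entry there and the column is as described in (P3). Given the lazy set, the expected number of entries kept by other lazy rows in the out-neighbours of $v$ is at most $2\gamma\kappa d^2=o(d)$. By Lemma \ref{l:B}(ii), w.h.p.\ every lazy row has at least $\kappa d/4$ leaves, and likewise every lazy column. Spread the weight $1$ evenly over the leaves of each lazy line, and put the weight $\theta/d$ on each ordinary edge.

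Let $S$ be a set of ordinary vertices and $x=\mathbf 1_{S^+}$. Since $\Gamma_n$ is regular, the net flow out of $S$ along ordinary edges is at most $1/d$ times the number of edges counted in (P2). The net flow along the leaves of $v$ is at most the weight of the leaves with $x_j\ne x_v$. So the total net flow is at most $C\sum_v\En'_v(x)\le\eta\,\partial^\circ S/d$ in absolute value. By the max-flow min-cut theorem, changing each ordinary weight by at most $\eta/d$ gives a circulation. Its throughput is $1$ at lazy vertices and $\theta+O(\eta)$ at ordinary ones. Completing it on the diagonal gives $p$.
\end{proof}

\subsection{Comparison of the determinants}

\begin{lem}\label{l:row}
Let $y,a_1,\dots,a_d\in\mathbb C$ and $\lambda>0$. Let $\xi_j$ be signs, $\beta_j$ Bernoulli variables of mean $\kappa$, and $\omega_j$ as above, all independent. Put
\begin{gather*}
P_0=\Prob\Bigl\{\Bigl|y+\sum\xi_ja_j\Bigr|\le\lambda\Bigr\},\qquad P_2=\Prob\Bigl\{\Bigl|\sum\beta_j\xi_ja_j\Bigr|\le n^6\lambda\Bigr\},\\
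P_1=\Prob\Bigl\{\Bigl|y+\sum\xi_j(1+n^{-8}\beta_j\omega_j)a_j\Bigr|\le(1+1/n)\lambda\Bigr\}.
\end{gather*}
Then $P_0\le(1-\gamma)P_1+\gamma P_2+n^{-3}$ and $P_0\le P_2+n^{-3}$.
\end{lem}

\begin{proof}
Let $m$ be the number of $j$ with $|a_j|>n^5\lambda$. By considering the event that $\beta_j=0$ for all these $j$, we get $P_1\ge(1-\kappa m)P_0$ and $P_2\ge1-\kappa m$. This settles $m=0$. If $1\le m<1/(8\kappa)$, then $P_0\le\min(1/2,Cm^{-1/2})$ by the Littlewood--Offord inequality \cite{Kl}. Hence $P_0\le P_2$ and
\[
(1-\gamma)P_1+\gamma P_2\ge P_0-C\sqrt\kappa+3\gamma/8\ge P_0 .
\]

Let $m\ge1/(8\kappa)$ and put $a'_j=\Re(e^{i\phi}a_j)$ with $\phi$ uniform. Outside an event of probability $n^{-4}$, at least $m$ of the $|a_j'|$ exceed $\lambda$. Fix such a $\phi$. Let $Y=\sum\beta_j\xi_ja'_j$, let $\psi\ge0$ be its characteristic function, and let $Q(\cdot)$ denote the largest probability of an interval of length $\lambda$. Then $Q(Y)\le1-c$. With $K=\lfloor1/(8\kappa)\rfloor$ we have $\prod|\cos sa_j'|\le\psi(2s)^K$.

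We use two classical facts. By Esseen's inequalities \cite[Ch.~III]{Pe}, $Q$ is at most $C\lambda$ times the integral of the modulus of the characteristic function over $|s|\le1/\lambda$, and the two are comparable if that function is nonnegative. By Kesten's inequality \cite{Ke}, a sum $S_K$ of $K$ independent copies of $Y$ satisfies $Q(S_K)\le CQ(Y)/\sqrt{K(1-Q(Y))}$. Therefore
\[
P_0\le CQ(S_K)\le C\sqrt\kappa\,Q(Y)\le C\sqrt\kappa\,\E\min(1,\lambda^2/Y^2),
\]
where the last step integrates $\psi$ against the Fej\'er weight. Averaging over $\phi$ gives $P_0\le C\sqrt\kappa P_2+n^{-3}$, and $\sqrt\kappa=o(\gamma)$.
\end{proof}

The determinant is affine in each line. Apply the first inequality to the rows in $\B$ one after another, with $y$ the term coming from the diagonal entry. Then condition on the moduli of the entries and apply the second inequality to the lazy columns. Each lazy vertex costs a factor $n^{12}$. So, uniformly in $\lambda>0$,
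\begin{equation}\label{compare}
\Prob\{|\det(d^{-1/2}X-z_n)|\le\lambda\}\le\Prob\{|\det N|\le n^{25\gamma n}\lambda\}+o(1).
\end{equation}
Since $n^{25\gamma n}=e^{o(n)}$, it is enough to prove Proposition \ref{pr:lower} for $N$. \textit{From now on we fix a pattern satisfying (P1)--(P4).}

\section{Uniform estimates for the blocks of \boldmath{$M$}}

Write $\rk(I,J)$ for the rank of $M[I,J]$, and $\rk_3(I,J)$ for its rank modulo $3$ when it contains no entry $-\zeta$. Let $f$ be the off-diagonal part of $p$. Each statement of this section also holds with rows and columns exchanged.

If $S$ is the set of ordinary vertices in $I\cap J$, then
\begin{equation}\label{three}
\rk(I,J)\ge|S|+\rk_3(I\setminus S,J\setminus S).
\end{equation}
Indeed, multiply the rows in $S$ by $3$ and reduce to the field $\mathbb Z[i]/3$. These rows become nonzero multiples of coordinate vectors. In particular $M[S,S]$ is invertible.

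\subsection{Elementary bounds}

\begin{lem}\label{l:elem}
W.h.p.\ the following hold.
\begin{itemize}
\item[(a)] If a block has rank at most $k$, and $I_1$, $J_1$ are removable sets of at most $k$ rows and at most $k$ columns, then $M[I_1,J_1]$ has at most $Ck\ell$ nonzero entries.
\item[(b)] If $R,O$ are disjoint sets of ordinary vertices and each column of $M[R,O]$ has at most $d^{0.02}$ nonzero entries, then $\rk_3(R,O)\ge e(R,O)/d-|R|d^{-0.4}$.
\item[(c)] If $M[R,O]$ has no essential row, $F\subset R$, and $f(F,j)\le d^{-1/4}$ for all $j\in O$, then $f(F,O)\le\frac12f(F,[n])+2|R|d^{-0.1}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The block has a maximal invertible submatrix $(I_0,J_0)$ avoiding $I_1$ and $J_1$. Then $M[I_1,J_1]=M[I_1,J_0]M[I_0,J_0]^{-1}M[I_0,J_1]$. If the left side contains $m$ signs, this has probability at most $2^{-m}$. There are at most $e^{Ck\ell}$ choices of the four sets.

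(b) Fix $R$ and a column basis modulo $3$, in one of $e^{C|R|\ell}$ ways, and condition on the basis. Its span projects isomorphically onto some set $R_0\subset R$ of coordinates. Consider another ordinary column outside $R$, with $a$ nonzero entries in $R_0$ and $a'$ in $R\setminus R_0$, where $1\le a+a'\le d^{0.02}$. If $a=0$, it is not in the span. Otherwise it lies there with probability at most $2^{-a'}$, and $(a+a')2^{-a'}\le a$. So the number of nonzero entries in those of these columns that lie in the span has mean at most $d|R_0|$. By Hoeffding's inequality it exceeds $d|R_0|+|R|d^{0.55}$ with probability at most $\exp(-|R|d^{0.06})$. The basis itself has at most $|R|d^{0.02}$ nonzero entries.

(c) Fix $R$, $F$ and a column basis, and condition on the basis. Its span contains no coordinate vector. By flipping one sign, any other column with $f(F,j)>0$ lies in the span with probability at most $1/2$. Hoeffding's inequality bounds the probability of a deviation $|R|d^{-0.1}$ by $\exp(-|R|d^{0.05})$. The basis has weight at most $|R|d^{-1/4}$.
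\end{proof}

Let $1/\ep$ be an integer. Call a block \textit{$\ep$-fat} if its rows can be split into $1/\ep$ removable sets, and so can its columns.

\begin{cor}\label{c:fat}
Every block $(I,J)$ contains an $\ep$-fat block $(I',J')$ with
\begin{equation}\label{peel}
\rk(I,J)\ge\rk(I',J')+(1-\ep)(|I\setminus I'|+|J\setminus J'|).
\end{equation}
On the event of Lemma \ref{l:elem}, any $k$ rows and $k$ columns of an $\ep$-fat block of rank at most $k$ span at most $Ck\ell/\ep^2$ nonzero entries. Also, the nonzero entries of any block of rank $r$ can be covered by $Cr\ell$ lines.
\end{cor}

\begin{proof}
Choose $(I',J')$ to minimize the right side of \eqref{peel}. Then every $I_1\subset I'$ has rank at least $\ep|I_1|$ in the dual of the row matroid, whose independent sets are the removable ones. Edmonds' partition theorem \cite{Ed} gives the splitting, and the same applies to columns. The second claim follows from Lemma \ref{l:elem}(a).

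For the last claim take $\ep=1/2$, so that at most $2r$ lines are lost. If the fat block has a matching of $k\ge r$ nonzero entries, then by Tur\'an's theorem it has an invertible diagonal submatrix of size $ck/\ell$. So $k\le Cr\ell$, and K\"onig's theorem gives the cover.
\end{proof}

\subsection{Bounds obtained modulo a prime}

Let $q$ be a prime with $d^2\le q\le\exp(d^{0.1})$. For $u\in\F_q^d$ let $\rho(u)=\max_y\Prob\{\sum\xi_ju_j=y\}$, and let $m(u)$ be the number of nonzero coordinates. Then $1/q\le\rho(u)\le1/2$ for $u\ne0$. Call $u\ne0$ \textit{structured} if $\rho(u)>(1+1/d)/q$, and \textit{unstructured} otherwise. The following is a counting form of the inverse Littlewood--Offord theorem, in the spirit of \cite{FJLS,CMMM}.

\begin{lem}\label{l:LO}
The sum of $\rho(u)^d$ over the structured $u$ is at most $e^{-d/2}$.
\end{lem}

\begin{proof}
For $T\subset[d]$ let $F(T)=\sum_{s\ne0}\prod_{j\in T}|\cos(2\pi su_j/q)|$. Then $\rho(u)\le(1+F(T))/q$, so $F>1/d$ for structured $u$. Let $k=50$ and $c_1=1/(8k^2)$. Starting from $T=\emptyset$, add coordinates as long as one of them multiplies $F$ by at most $1-c_1$. This stops after $C\log q$ steps, so there are $e^{o(d)}$ possible pairs $(T,u_T)$. Fix one, and put $F=F(T)$.

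Let $s\ne0$ be random with probabilities proportional to the terms of $F$. All other coordinates of $u$ lie in $H=\{x:\E\sin^2(2\pi sx/q)\le2c_1\}$. The function $(\E\sin^2(2\pi sx/q))^{1/2}$ is subadditive in $x$. So the $k$-fold sumset of $H$ lies in $H'=\{x:\E\cos(4\pi sx/q)\ge1/2\}$.

The last expectation sums to zero over $x$, so $|H'|\le2q/3$. Parseval's identity gives $|H'|\le4q/F$. Hence $|H'|\le5q/(1+F)$, and $|H|\le1+q/(10(1+F))$ by the Cauchy--Davenport theorem. Thus $|H|\rho(u)\le0.6$, and the pair $(T,u_T)$ contributes at most $0.6^{d-|T|}$.
\end{proof}

For unstructured vectors we will use that $\rho(u)^d\le eq^{-d}$ and $\sum_ue^{(d-m(u))/5}\le Cq^d$. We pass from these local sums to global ones by Finner's inequality \cite{Fi}, in analogy with Kahn's bound for independent sets \cite{Ka}. It states that if the coordinate $u_i\in\F_q$ occurs in $k_i\le k$ of the functions $F_j\ge0$, then
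\begin{equation}\label{finner}
\sum_u\prod_jF_j\le q^{\sum_i(1-k_i/k)}\prod_j\Bigl(\sum F_j^k\Bigr)^{1/k},
\end{equation}
where each inner sum is over the arguments of $F_j$.

We use primes $q\equiv1\pmod4$, each with a fixed reduction map $\mathbb Z[i]\to\F_q$. If a block has a left kernel vector that vanishes nowhere on a set $T$, then it has such a vector with coordinates in $\mathbb Z[i]$ of modulus at most $e^{Cn\ell}$. So among any $n^3$ of these primes there is one modulo which this vector still vanishes nowhere on $T$.

For a block $(I,J)$ denote by $S$, $A$, $B$ the sets of ordinary vertices in $I\cap J$, $J\setminus I$ and $I\setminus J$ respectively. For $k\ge1$ call the block \textit{$k$-critical} if it has no essential line, $|S|+\partial S\le dk$, and $\rk(I,J)\le|S|+k$.

\begin{lem}\label{l:U}
W.h.p.\ every $k$-critical block has the following properties.
\begin{itemize}
\item[(i)] There is $U\subset S$ with $|S\setminus U|\lesssim\delta^{-2}k$ and $|U|+\rk(I,J\setminus U)-\rk(I,J)\lesssim\delta^2k$.
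\item[(ii)] There is $I^*$ with $S\subset I^*\subset I$ and $|I^*\setminus S|\lesssim\delta^{-2}k$ such that $M[I^*,J]$ has a left kernel vector vanishing nowhere on $S$.
\end{itemize}
\end{lem}

\begin{proof}
We may take $k$ integer. Fix $n^3$ primes with $\delta^{-2}\le\log q\le\delta^{-2}+1$. By sampling, choose $T\subset S$ with $|T|\le Ck\ell$ that contains an in-neighbour of every vertex having at least $d/2$ in-neighbours in $S$. Extend $S$ to a row basis. Each row of $T$ occurs in a linear relation between this basis and one more row. So there is $I_1\supset S$ with $|I_1\setminus S|\le Ck\ell$ and a left kernel vector $u$ of $M[I_1,J]$ that vanishes nowhere on $T$ modulo one of our primes $q$. By Lemma \ref{l:count} there are at most $\exp(Ck\ell^2)$ choices of $(q,S,I_1)$.

For $j\in S$ let $u^j\in\F_q^d$ list the values of $u$ on the in-neighbours of $j$ in $S$, padded by zeros. Put $h_j=0$ if $u^j=0$. Otherwise put $h_j=1-m(u^j)/d$, increased by $1$ if $u^j$ is structured. The columns are independent, so Lemma \ref{l:LO} and \eqref{finner} with exponent $d$ give
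\[
\E\sum_{u\in\F_q^{I_1}:\ uM[I_1,S]=0}\exp\Bigl(\sum_{j\in S}h_j/10\Bigr)\le q^{|I_1\setminus S|+\partial S/d}C^{|S|/d}.
\]
By Markov's inequality and a union bound, w.h.p.\ we always have $\sum h_j\lesssim\delta^{-2}k$. Also $u^j=0$ for at most $2k$ vertices $j\in S$. So the set $U$ of $j\in S$ with unstructured $u^j$ satisfies $|S\setminus U|\lesssim\delta^{-2}k$. Moreover $\sum_jm(u^j)/d$ is at most the size of the support of $u$ in $S$, so $u$ has $\lesssim\delta^{-2}k$ zeros in $S$. Adding to $I_1$ one row for each zero proves (ii).

Let $U_1\subset U$ be a removable set of $m$ columns of $(I,J)$. It is also removable in $(I_1,J)$. So the left kernel of $M[I_1,J]$ is determined by the columns $S\setminus U_1$ and at most $|I_1\setminus S|+m$ columns outside $S$. Fix all these sets and condition on these columns. Each $j\in U_1$ annihilates the kernel, which contains a vector that is unstructured at $j$ modulo $q$. This has probability at most $(2/q)^m$, while there are at most $\exp(Ck\ell^2+Cm\ell)$ choices. Hence w.h.p.\ $m\lesssim\delta^2k$ always. The largest possible $m$ equals $|U|+\rk(I,J\setminus U)-\rk(I,J)$.
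\end{proof}

\begin{lem}\label{l:wide}
W.h.p.\ the following holds. Let $M[R,J]$ have no essential row, and let $R_0$, $J_0$ be the ordinary parts of $R$, $J$. Then
\[
\partial R_0/d\lesssim|R\setminus R_0|+|R_0\setminus J_0|+e(R_0,J_0^c)/d+1+|R|/d .
\]
\end{lem}

\begin{proof}
Fix $n^3$ primes in $[n^5,2n^5]$. Modulo one of them there is a left kernel vector $u$ with support $R$. Let $x_j=e(R_0,j)/d$. Choose $T\subset R_0$ with $|T|\le C\ell(1+|R|/d)$ that contains an in-neighbour of every $j$ with $x_j\ge1/3$. Fix $q$, $T$ and the values of $u$ on the lazy vertices. For given sizes this can be done in $\exp(C\ell(1+|T|+|R\setminus R_0|))$ ways.

Let the ordinary coordinates of $u$ vary, with $R_0$ their support, subject only to $x_j<1/3$ for all $j$ without an in-neighbour in $T$. Put $\lambda=\ell^3$. If column $j$ is ordinary and annihilates $u$, give it the weight $e^{(1-x_j)/10}$ when $j\in R_0$, and the weight $1$ when $j\notin R_0$. Give every other column the weight $\exp(-\lambda x_j-\lambda\mathbf 1_{j\in R_0})$.

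Let $u^j$ list the ordinary coordinates at the in-neighbours of $j$, padded by zeros, and let $\bar\rho=\min(\rho(u^j),1/2)$. The expected weight of column $j$ is at most
\[
F_j=\bar\rho\, e^{(1-x_j)/10}+e^{-\lambda}\quad(j\in R_0),\qquad F_j=\bar\rho+(1-\bar\rho)e^{-\lambda x_j}\quad(j\notin R_0).
\]
We sum $F_j^{d+1}$ over $(u_j,u^j)$. The zero argument contributes $1$.

If $j\in R_0$ or $x_j\ge\ell^{-3/2}$, then $F_j\le(1+1/d)\bar\rho\, e^{(1-x_j)/10}$. By Lemma \ref{l:LO} these arguments contribute at most $C$, and those with $x_j<1/3$ contribute at most $e^{-cd}$. For the remaining nonzero arguments, $F_j\le\exp(-\min(\lambda x_j,1)/4)$, and at most $(qd)^m$ of them have $x_j=m/d$. They contribute at most $n^{-2}$.

By \eqref{finner} with exponent $d+1$, the expected sum over $u$ of the product of the weights is at most $C^{1+|T|}$. For our kernel vector, $\sum_{j\in R_0}(1-x_j)=\partial R_0/d$. So the logarithm of this product is at least
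\[
\partial R_0/(10d)-(\lambda+1)\bigl(|R_0\setminus J_0|+e(R_0,J_0^c)/d\bigr).
\]
Markov's inequality and a union bound finish the proof.
\end{proof}

\subsection{Excursions}

Fix at every vertex a pairing of incoming with outgoing edges. Then each edge leaving a set $S$ starts a trail, which we stop at its first return to $S$. These $\partial S$ edge-disjoint trails are the \textit{excursions}. The first and the last vertex outside $S$ are the \textit{ends} of an excursion. For a block with sets $S,A,B$, call an excursion \textit{bad} unless both ends lie in $A$ or both lie in $B$.

\begin{lem}\label{l:exc}
W.h.p., for every $k$-critical block with $m$ bad excursions there is a set $H$ with $|H|\le Ckd^{0.1}$ and $e(S,A\setminus H)\le C(m+kd^{0.96})$.
\end{lem}

\begin{proof}
Take $I^*$ from Lemma \ref{l:U}(ii) and a column basis $J_0\supset S$ of $M[I^*,J]$. Choose by a fixed rule a left kernel vector $u$ of $M[I^*,J_0]$ vanishing nowhere on $S$. All columns in $A$ annihilate $u$. In the same way choose a right vector $v$ annihilated by all rows in $B$. Let $Z$ be the set of vertices outside $S$ that index these two blocks. Then $|Z|\lesssim\delta^{-2}k$, and there are at most $\exp(kd^{0.01})$ choices of all these sets. Let $H$ consist of $Z$ and the vertices outside $S$ with at least $d^{0.9}$ in-neighbours or at least $d^{0.9}$ out-neighbours in $S$.

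Condition on all signs except those on edges between $S$ and $(S\cup Z)^c$. This fixes $u$ and $v$. For ordinary $j\notin S\cup H$, say that column $j$ passes if it annihilates $u$, and that row $j$ passes if it annihilates $v$. These events are independent. A line with $s\ge1$ entries in $S$ passes with probability at most $\min(1/2,Cs^{-1/2})$. By Chernoff's bound, the passing lines with $s>d^{0.1}$ have at most $kd^{0.96}$ entries in $S$, except with probability $\exp(-kd^{0.06})$.

Fix also $A\cap H$ and $B\cap H$, in one of $\exp(Ckd^{0.1})$ ways. Let $\mathcal X$ be the set of excursions whose first end is not in $A\cap H$ and whose last end is not in $B\cap H$. Say that an excursion fails unless its first end is a passing column with $s\le d^{0.1}$ or its last end is a passing row with $s\le d^{0.1}$. Each excursion fails with probability at least $1/4$, and each line affects at most $d^{0.1}$ of these events. By the bounded differences inequality, at least $|\mathcal X|/4-kd^{0.9}$ members of $\mathcal X$ fail, except with probability $\exp(-ckd^{0.7})$.

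A member of $\mathcal X$ that is not bad starts at a passing column or ends at a passing row. Hence $|\mathcal X|\le C(m+kd^{0.96})$. Finally, an excursion with first end in $A\setminus H$ is bad or belongs to $\mathcal X$.
\end{proof}

\section{The rank inequality}

\begin{thm}\label{th:rank}
There is $c_0>0$ such that w.h.p.\ the following holds for all blocks $(I,J)$ without marked entries. Let $Y$ be a set of ordinary vertices whose rows and columns each have at most $d^{0.95}$ nonzero entries in the block. Let $\Pi$ be a matching of nonzero entries of $M[Y,Y]$. Then
\begin{equation}\label{rank}
\rk(I,J)\ge p(I,J)-\delta\,p(I^c,J^c)+c_0|I\cap J\cap Y|+\frac{c_0}\ell|\Pi\cap(I\times J)| .
\end{equation}
\end{thm}

We work on the events of Section 4, so this section is deterministic. Put $1/\ep=\lceil\delta^{-6}\rceil$.

\subsection{Fat blocks}

\begin{lem}\label{l:fat}
Let $(I,J)$, $Y$, $\Pi$ be as in Theorem \ref{th:rank}, and suppose that the block is $\ep$-fat of rank $r$. Put $\sigma=r-p(I,J)$. Let $d\chi$ be the number of ordinary edges of the block in columns that have at most $d^{0.02}$ nonzero entries in the block. Then
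\begin{gather}
|S\cap Y|+|\Pi\cap(I\times J)|/\ell+e(B,A)/d\le C(\sigma+rd^{-0.02}),\label{fat1}\\
r\le C(\sigma_++\chi).\label{fat2}
\end{gather}
\end{lem}

\begin{proof}
Assume $r\ge1$ and put $\nu=|\Pi\cap(I\times J)|$. We choose a \textit{core} of $O(r\ell)$ lines, consisting of:
\begin{itemize}
\item a cover of the nonzero entries, given by Corollary \ref{c:fat};
\item the rows and columns of $S$ and of the $\nu$ matched entries;
\item the lazy lines with positive $p$-weight in the block.
\end{itemize}
The lazy rows here are linearly independent by (P3), and so are the lazy columns. By Corollary \ref{c:fat}, fewer than $2r\ell$ other lines have more than $d^{0.02}$ nonzero entries, and we add these to the core. The remaining lines are \textit{outer}. An outer row and an outer column meet in a zero entry.

In this proof an error means a term $O(r\ell d^{-0.03})$. By Corollary \ref{c:fat} and (P3), the $f$-weight between core rows and core columns is an error.

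Call an outer column \textit{usable} if it is ordinary and has no nonzero entry in a lazy row or a row of $Y$. The other ordinary outer columns contain $O(r\ell d^{0.97})$ nonzero entries. Let $dx$ be the number of nonzero entries in usable columns, and let $dx^\circ$ be the number of those in rows outside $S$. Define usable rows, $y$ and $y^\circ$ symmetrically. Let $h$ be the number of lazy core lines with positive weight on outer lines.

The block formed by the core rows and the outer columns has no essential row. By Lemma \ref{l:elem}(c), the number of core rows that have more than $2/3$ of their total $f$-weight on outer columns is an error. The same holds for columns. Hence, up to errors,
\begin{equation}\label{pfat}
p(I,J)\le\theta(x+y)+(1-\theta)|S|+0.7h,\qquad y\le y^\circ+0.7|S| .
\end{equation}
We claim that, up to errors,
\begin{equation}\label{rfat}
r\ge x+y+h+|S\cap Y|,\qquad r\ge x+y+c\nu/\ell,\qquad r\ge|S|+x^\circ+y^\circ+h .
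\end{equation}

Lemma \ref{l:elem}(b) gives an invertible submatrix of size about $x$ in the usable columns, and one of size about $y$ in the usable rows. Add to them any lazy core lines, core lines of $Y$, and outer lines that are not usable. The resulting matrix is block triangular, so the ranks add. Adding the lines of the matched entries gives the second bound, by Corollary \ref{c:fat}.

For each of the $h$ lazy lines choose an outer line on which it has positive weight. By (P3) these $2h$ lines span a triangular matrix of rank $h$ modulo $3$. Adding them and the lines of $S\cap Y$, and using \eqref{three}, gives the first bound. For the third bound apply \eqref{three} to the whole block first. Then make the same construction modulo $3$ outside $S$.

Take the convex combination of \eqref{rfat} with coefficients $0.9\theta$, $0.1\theta$, $1-\theta$, and subtract the first inequality of \eqref{pfat}. Up to errors,
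\[
\sigma\ge c(|S\cap Y|+\nu/\ell+x^\circ+y^\circ),\qquad e(B,A)/d\le x^\circ+y^\circ .
\]
This proves \eqref{fat1}. The third bound in \eqref{rfat} and \eqref{pfat} give $\sigma\ge0.3\theta|S|+0.3h-x-y^\circ$ up to errors. So $|S|$, $h$, $y$ and $p(I,J)$ are at most $C(\sigma_++x)$ up to errors. Since $r=\sigma+p(I,J)$ and $x\le\chi$, we get \eqref{fat2}.
\end{proof}

\subsection{Proof of Theorem \ref{th:rank}}

Let $w$ be obtained from $p$ by adding $c_0$ to the diagonal entries in $Y$ and $c_0/\ell$ to the entries of $\Pi$. We take $c_0\le\theta/8$ and $c_0\le1/(2C)$, with $C$ from \eqref{fat1}. For $i\in I$ and $J_1\subset J$,
\begin{equation}\label{slack}
1-w(i,J_1)\ge\tfrac\theta2\max\{p(i,J_1^c),\mathbf 1_{i\in Y}\},
\end{equation}
and similarly for columns. Suppose that \eqref{rank} fails, that is,
\begin{equation}\label{viol}
\rk(I,J)<w(I,J)-\delta\,p(I^c,J^c).
\end{equation}
By \eqref{slack}, deleting an essential line preserves \eqref{viol}. So we may assume that there is no essential line. Put
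\[
\beta=w(I,J)-w(S,S).
\]
We will show that $\beta\ge c$ and $\beta\lesssim\delta\beta$, which is impossible.

\medskip\noindent\textbf{Step 1. The block is $C\beta$-critical.}
Since $w(S,S)\le|S|\le\rk(I,J)<w(I,J)$, we have $\rk(I,J)<|S|+\beta$ and $\beta>|S|-w(S,S)$. So $\partial^\circ S\le Cd\beta$ by \eqref{slack}, and $\partial S^+\le Cd\beta$ by (P2).

No edge inside $S$ is marked. Count the edges starting in $S\cap\B$, using (P1) and then (P4) for $S^+$. This gives
\[
|S\cap\B|\le C\beta+|S^+|/d+o(1).
\]
By (P1), $|S^+\setminus S|\le2\gamma|S^+|+C\beta$. Together with Lemma \ref{l:B}(iii) this yields $|S^+|\le Cd\beta+o(1)$.

It follows that $\beta\ge c$ if $|S|>d/2$. If $1\le|S|\le d/2$, then $\partial^\circ S\ge d/3$, and if $S=\emptyset$, then $\beta>\rk(I,J)\ge1$. So always $\beta\ge c$, and therefore $|S|\le Cd\beta$ and $|S\cap\B|\le C\beta$.

An in-crowded vertex of $S$ receives at least $\alpha d/2$ ordinary edges from $\B$, and each of these starts in $S\cap\B$ or enters $S$. So $S$ has at most $C\beta/\alpha$ in-crowded vertices, and similarly for out-crowded ones. By (P3), the lazy lines have total weight at most $C\beta d^{-0.2}$ on the lines of $S$. Thus
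\begin{equation}\label{beta}
\beta\le w(I,A)+w(B,J)+C\beta d^{-0.2}.
\end{equation}

Each vertex of $S^+\setminus S$ has at least $d/3$ ordinary in-crowded out-neighbours. The corresponding edges either are counted in (P2) or end at in-crowded vertices of $S$. Hence $|S^+\setminus S|\le C(\eta+\gamma/\alpha)\beta$, and at most $C\eta d\beta$ edges join $S$ to lazy vertices. In particular $\partial S\le Cd\beta$.

\medskip\noindent\textbf{Step 2. Decomposition.}
Take $U$ from Lemma \ref{l:U}. By that lemma, $\rk(I,J\setminus U)\lesssim\delta^{-2}\beta$. Let $(I',J')$ be the $\ep$-fat block that Corollary \ref{c:fat} gives for $(I,J\setminus U)$, and let $r,\sigma,\chi$ be its parameters from Lemma \ref{l:fat}. Put $W=I\setminus I'$ and $W'=J\setminus(U\cup J')$. Then $r,|W|,|W'|\lesssim\delta^{-2}\beta$, and
\[
|U|+|W|+|W'|+r-\rk(I,J)\lesssim\delta^2\beta .
\]
On the other hand, $w(I,J)\le|U|+w(I,W')+w(W,J')+w(I',J')$. By \eqref{fat1} we have $\sigma\ge-rd^{-0.02}$ and $r-w(I',J')\ge(\sigma-rd^{-0.02})/2$. So \eqref{viol} implies
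\begin{equation}\label{tight}
\delta\,p(I^c,J^c)+\sum_{i\in W}\bigl(1-w(i,J')\bigr)+\sum_{j\in W'}\bigl(1-w(I,j)\bigr)+\sigma_+\lesssim\delta^2\beta .
\end{equation}
The diagonal entry of a vertex in $A\cup B$ is outside the block. So \eqref{slack} and \eqref{tight} give $|W\cap B|+|W'\cap A|\lesssim\delta^2\beta$. With \eqref{fat1} this gives $e(B,A)\lesssim\delta^2d\beta$.

\medskip\noindent\textbf{Step 3. The fat block is small.}
Let $D$ be the set of ordinary vertices outside $I\cup J$. The edges from $A$ to $B$ and the diagonal entries of $D$ lie in $I^c\times J^c$. By \eqref{tight}, $e(A,B)+d|D|\lesssim\delta d\beta$. In particular $\partial^\circ A\le Cd\beta$.

A bad excursion has a lazy end, or an end in $D$, or one end in each of $A$ and $B$. In the last case it enters or leaves $A^+$ along an edge not incident to $S$. This edge has a lazy endpoint or joins $A$ to $B\cup D$. By Step 1 and (P2), there are $\lesssim\delta d\beta$ bad excursions. With $H$ from Lemma \ref{l:exc},
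\[
d\chi\le e(S,A\setminus H)+e(B,A)+d^{0.02}(|H|+|S\setminus U|)\lesssim\delta d\beta .
\]
So $r\lesssim\delta\beta$ by \eqref{fat2}, and the nonzero entries of $M[I',J']$ have a cover of $\lesssim\delta\beta$ lines.

\medskip\noindent\textbf{Step 4. Conclusion.}
Let $R$ consist of $W$ and the rows of this cover, and let $J_1$ be $J'$ without the columns of the cover. The rows in $I\setminus R$ vanish on $J_1$. So $M[R,J_1]$ has no essential row. By \eqref{slack} and \eqref{tight},
\begin{equation}\label{miss}
p(R,J_1^c)+|R\cap Y|\lesssim\delta\beta,\qquad |R|\lesssim\delta^{-2}\beta .
\end{equation}

If $|R|\le\sqrt d$, then Lemma \ref{l:elem}(c) with $F=R$ and \eqref{miss} give $|R|\lesssim\delta\beta$. Otherwise apply Lemma \ref{l:elem}(c) to the set $F$ of lazy rows of $R$. It gives $|F|\lesssim\delta\beta$. Then Lemma \ref{l:wide}, (P1) and \eqref{miss} give
\[
\partial(R\setminus F)/d\lesssim\delta\beta+\gamma|R|+|R|d^{-1/2}\lesssim\delta\beta .
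\]
Since $A$ is disjoint from $R$, in both cases $w(W,A)\lesssim\delta\beta$. Therefore
\[
w(I,A)\le w(W,A)+|W'\cap A|+w(I',J')\lesssim\delta\beta .
\]
Steps 2--4 with rows and columns exchanged give $w(B,J)\lesssim\delta\beta$. By \eqref{beta}, $\beta\lesssim\delta\beta$. \qed

\begin{rema}
Theorem \ref{th:rank} is false for entries with an atom at zero, because the edges that cross a narrow cut in one direction may all vanish. In the proof we used that $p$ is supported on the nonzero entries of $M$.
\end{rema}

\section{Lower bound for the regularized determinant}

Sums over $e$ run over the nonzero entries of $N$, and $e\subset V$ means that both indices of $e$ lie in $V$. We write $g^\pm=\max(\pm g,0)$.

\begin{pro}\label{pr:reg}
Let $1\le\Lambda\le\delta^{-1/2}$. W.h.p., for every set $V$ of ordinary vertices and all $t,b$ with $g_e\le\Lambda$ for $e\subset V$,
\[
\Phi(N[V,V];t,b)\ge\sum_{e\subset V}p_e(g_e+\delta g_e^-)-\theta n-C\ell|V^c|-o(n).
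\]
The event and the term $o(n)$ do not depend on $\Lambda$.
\end{pro}

\begin{proof}
Condition on the variables $\omega$ and write $\Phi=\Phi(N[V,V];t,b)$.

\smallskip\noindent\textbf{Concentration.} We claim that w.h.p.
\begin{equation}\label{conc}
|\Phi-\log\E e^\Phi|\le nd^{-1/4}
\end{equation}
for all $V$ and all $t,b$ with $e^{g_e}\le Cd^{0.2}$ for $e\subset V$. As in \cite{GZ}, write $\log(1+s^2)$ as a difference of two even convex Lipschitz functions. Then $\Phi$ is a difference of two convex functions of the signs, with Lipschitz constants $C(nd^{-0.8})^{1/2}$. By Talagrand's inequality \cite{Ta}, for fixed $(V,t,b)$ the left side of \eqref{conc} exceeds $nd^{-1/4}/2$ with probability at most $\exp(-cnd^{0.3})$.

A net of $e^{Cn\ell}$ triples suffices. Indeed, sort the numbers $t_j,b_i$, shrink every gap longer than $n$ to $n$, translate, and round to multiples of $n^{-3}$. This changes $\Phi$ by $O(1)$ for every choice of signs.

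\smallskip\noindent\textbf{A reference scaling.} Consider the bipartite graph $G$ of the rows and columns in $V$, with edge weights $|N_e|^2$. Each vertex $v$ has a partner $v'$, joined to it by a diagonal entry of weight $1-\theta$. It also has $d_v\le d$ light edges, of weight $(1+O(n^{-8}))/d$. Put
\[
\epsilon=d^{-0.1},\qquad a=\sqrt{\theta+\epsilon},\qquad h=\frac a{1+\epsilon},\qquad u_v=a-\frac{hd_v}d\in[c\epsilon,1].
\]
Let $Z(G)$ be the sum over all matchings of the product of the edge weights and of the $u_v$ at unmatched vertices. Take $b^0=\log u$ on rows and $t^0=-\log u$ on columns. Expanding the minors in \eqref{Phi} gives $\E e^{\Phi}=Z(G)/\prod u_v$ at $(t^0,b^0)$, as in \cite{GG}. Let $\pi_e$ be the probability that $e$ belongs to the corresponding random matching. We show that
\begin{equation}\label{marg}
\pi_e=(1+O(\epsilon))\,p_e .
\end{equation}

For an induced subgraph $G'$ let $R_v(G')=Z(G'-v)/Z(G')$. By the Heilmann--Lieb recursion \cite{HL} these ratios lie in $[c\epsilon,C/\epsilon]$. If $v'\in G'$, two steps of the recursion give
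\[
R_v(G')=\frac{A'}{AA'+1-\theta},\qquad A=u_v+\sum_x|N_{vx}|^2R_x(G'-v),\qquad A'=u_{v'}+\sum_x|N_{v'x}|^2R_x(G'-v-v'),
\]
with sums over light edges. The values $A=A'=a$ give $R_v=h$. The map $(\log A,\log A')\mapsto\log R_v$ is $1$-Lipschitz in the maximum norm.

Let $\Delta_k$ be the maximum of $|\log(R_v(G')/h)|$ over subgraphs with at most $k$ vertices deleted and $v,v'\in G'$. In each sum above $O(k+1)$ neighbours are missing or have lost their partner. Since $u_v\ge c\epsilon$,
\[
\Delta_k\le\Delta_{k+2}-c\epsilon\min(\Delta_{k+2},1)+C(k+1)/(d\epsilon^2).
\]
Iterating from $k=C\ell/\epsilon$ gives $\Delta_k\le d^{-1/2}$ for bounded $k$. A light edge has $\pi_{ij}=|N_{ij}|^2R_i(G)R_j(G-i)$, and a diagonal one has $\pi_e=(1-\theta)/(AA'+1-\theta)$. With (P3) this proves \eqref{marg}.

To bound $Z(G)$ from below, lower all $u_v$ to $c\epsilon$ and all light weights to $1/d$. Then add the missing rows and columns of $P+(1-\theta)I$ one at a time. Each addition multiplies $Z$ by at most $C/\epsilon$, and the final sum is at least $\per(P+(1-\theta)I)$. By \eqref{per},
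\begin{equation}\label{Zlow}
\log Z(G)\ge-\theta n-C\ell|V^c|-o(n).
\end{equation}

\smallskip\noindent\textbf{Convexity.} Let $s=1/(2\Lambda)$. The bound \eqref{conc} applies at $(t^0,b^0)$ and at $(1-s)(t^0,b^0)+s(t,b)$. By Jensen's inequality, $\log\E e^\Phi$ increases between these points by at least $s\sum\pi_e(g_e-g^0_e)$. Convexity of $\Phi$ now gives
\[
\Phi(N[V,V];t,b)\ge\log Z(G)-\sum_v\log u_v+\sum_{e\subset V}\pi_e(g_e-g_e^0)-C\Lambda nd^{-1/4}.
\]
Since $u_v\le1$, we have $-\sum\log u_v-\sum\pi_eg_e^0\ge0$. Insert \eqref{Zlow}, and multiply the right side by $1-2\delta$, which is allowed because $\Phi\ge0$. By \eqref{marg}, $(1-3\delta)p_e\le(1-2\delta)\pi_e\le(1-\delta)p_e$. Since $\delta\Lambda=o(1)$, the claim follows.
\end{proof}

\section{Proof of Proposition \ref{pr:lower}}

\subsection{Choice of the scaling}

\begin{lem}\label{l:scale}
W.h.p.\ there are $t,b$ such that $g\le L$ on all marked entries and
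\[
\log|\det N|^2\ge T-1,\qquad\text{where}\quad T=\Phi(N;t,b)-\sum_ep_eg_e .
\]
\end{lem}

\begin{proof}
We use the rank formula for mixed matrices \cite[Section 4.2]{Mu}. It says that $\det N$ is a nonzero polynomial in the variables $\omega$ if and only if every block without marked entries has rank at least $|I|+|J|-n$. Since $|I|+|J|-n=p(I,J)-p(I^c,J^c)$, this holds by Theorem \ref{th:rank}. By the Schwartz--Zippel lemma, $N$ is invertible w.h.p. Let $G=N^{-1}$.

The determinant and the cofactors of $N$ are affine in each $\omega$. An affine function $F$ satisfies $|\partial_\omega F|\le n^5|F|$ except with probability $3n^{-5}$. So w.h.p.\ $|\partial_\omega G_{lk}|\le2n^5|G_{lk}|$ for all $l,k$ and all $\omega$. For a marked entry $(i,j)$ this reads
\[
|G_{li}||G_{jk}|\le2n^{13}\sqrt d\,|G_{lk}| .
\]
Define $e^{t_j/2}=\max_k|G_{jk}|$ and $e^{-b_i/2}=n\max_l|G_{li}|e^{-t_l/2}$. Then $g_{ij}\le30\ell$ on marked entries. All entries of $\widetilde N^{-1}$ are at most $1/n$ in modulus, so
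\[
\Phi(N;t,b)\le\log|\det\widetilde N|^2+1=\log|\det N|^2+\sum_j t_j-\sum_i b_i+1 .
\]
Finally $\sum t_j-\sum b_i=\sum p_eg_e$, because $p$ is doubly stochastic.
\end{proof}

By \eqref{compare} it remains to show that $T\ge-\theta n-o(n)$. We may assume $T\le0$.

\subsection{Contribution of the large entries}

Let $Y$ be the set of ordinary vertices whose row and column each have at most $d^{0.95}$ nonzero entries with $g>L$. By (P1), (P4) and Lemma \ref{l:B}(iii) for $S=[n]$, at most $C\alpha dn$ off-diagonal nonzero entries have $g>L$. Their total $p$-weight is at most $C\alpha n$, and $|Y^c|\le Cnd^{-0.05}$. Put
\[
\Psi(\lambda)=\sum_{i\in Y}(g_{ii}-\lambda)_+ .
\]

\begin{lem}
For every $\lambda\ge L$ and every matching $\Pi$ of nonzero entries of $N[Y,Y]$,
\begin{equation}\label{floor}
\Phi(N;t,b+\lambda-L)\ge\sum_ep_e\bigl((g_e-\lambda)_+-\delta g_e^-\bigr)-\delta\lambda n+c_0\Psi(\lambda)+\frac{c_0}\ell\sum_{e\in\Pi}(g_e-\lambda)_+ .
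\end{equation}
\end{lem}

\begin{proof}
The blocks $I_s=\{i:b_i<s\}$, $J_s=\{j:t_j>s+\lambda\}$ have no marked entries. Integrating \eqref{rank} over $s$ shows that $\int\rk(I_s,J_s)\,ds$ is at least the right side of \eqref{floor}.

Order the rows by increasing $b_i$ and the columns by decreasing $t_j$. Gaussian elimination gives an invertible lower triangular $Q_1$ and an invertible upper triangular $Q_2$ such that $Q_1NQ_2$ is a partial permutation matrix. The ranks of the leading blocks are unchanged. So the integral equals the sum of $g_e-\lambda$ over the $k$ nonzero entries of this matrix that have $g_e>\lambda$.

These $k$ entries span a nonzero minor of $Q_1NQ_2$. By the Cauchy--Binet formula and triangularity, $N$ has a nonzero $k\times k$ minor $(I,J)$ for which $t(J)-b(I)-\lambda k$ is at least the integral. The entries of $3n^{18}\sqrt d\,N$ lie in $\mathbb Z[i]$, so $|\det N[I,J]|^2\ge e^{-Lk}$. Keeping only this term in \eqref{Phi} proves \eqref{floor}.
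\end{proof}

Take $\lambda=L$ in \eqref{floor} and use $T\le0$. This gives, for every $\Pi$,
\begin{equation}\label{apriori}
\Psi(L)\le Cn\ell,\qquad\sum_{e\in\Pi}(g_e-L)_+\le Cn\ell^2 .
\end{equation}

\subsection{Combining the two bounds}

Let $\lambda_k=\ell^5(4\ell^3)^k$ for $0\le k\le k_0=\lceil(\log\ell)^{3/2}\rceil$. By \eqref{deg}, $\lambda_{k_0}=d^{o(1)}$. There is $k\ge1$ with
\begin{equation}\label{window}
2\bigl(\Psi(\lambda_{k-1})-\Psi(\lambda_k)\bigr)\le c_0\Psi(\lambda_k)+o(n).
\end{equation}
Indeed, if this fails without the term $o(n)$ for all $k<k_0$, then $\Psi(\lambda_{k_0-1})\le(1+c_0/2)^{1-k_0}Cn\ell=o(n)$, and $k=k_0$ works. Put $\Lambda=\lambda_k/2$.

Let $\Pi$ be a maximal matching among the nonzero entries of $N[Y,Y]$ with $g>\Lambda$, diagonal entries included. Obtain $V$ from $Y$ by deleting all indices that occur in $\Pi$. Then $g_e\le\Lambda$ for $e\subset V$, and by \eqref{apriori}
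\[
|V^c|\le Cnd^{-0.05}+Cn\ell^2/\Lambda .
\]
In particular $\ell|V^c|=o(n)$ and $\Lambda\ell^{-3}|V^c|=o(n)$.

The function $\log(1+s^2)-\log(1+e^{L-2\Lambda}s^2)$ is nonnegative and increasing in $s\ge0$. The singular values of a submatrix do not exceed the corresponding singular values of the matrix. Also $\Phi(N[V,V];t,b+2\Lambda-L)\le1$. Therefore
\[
\Phi(N;t,b)\ge\Phi(N;t,b+2\Lambda-L)+\Phi(N[V,V];t,b)-1 .
\]
Insert \eqref{floor} with $\lambda=2\Lambda$ and Proposition \ref{pr:reg}, and subtract $\sum p_eg_e$. The terms with $e\subset V$ cancel, and we obtain
\[
T\ge-\theta n+c_0\Psi(\lambda_k)-\sum_{e\not\subset V}p_e\min(g_e^+,2\Lambda)-o(n).
\]

In the last sum, the entries with $g_e\le\Lambda\ell^{-3}$ contribute at most $2\Lambda\ell^{-3}|V^c|=o(n)$. All other entries have $g_e>L$. Those that are off-diagonal, or diagonal with index outside $Y$, contribute at most $C\Lambda nd^{-0.05}=o(n)$. Since $\Lambda\ell^{-3}=2\lambda_{k-1}$, the remaining diagonal entries contribute at most $2(\Psi(\lambda_{k-1})-\Psi(\lambda_k))$. By \eqref{window}, $T\ge-\theta n-o(n)$. This proves Proposition \ref{pr:lower}, and with it Theorem \ref{th:main}. \qed

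\end{document}
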